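\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Tr}{\mathcal{T}r}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sur}{\mathsf{Surfaces}}
\newcommand{\gl}{\gamma_1,\ldots,\gamma_\ell}
\newcommand{\ec}{\chi^{(2)}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
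\newcommand{\G}{\mathcal{G}}

\title{Matrix Group Integrals and Mapping Class Groups\\ for Closed Surface Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be the fundamental group of a closed surface $X$ with $\chi(X)<0$, orientable or not. We consider expected products of traces of elements of $\Gamma$ under a random representation into $\OO(n)$, $\Sp(n)$ or $\SU(n)$. We show that they have an asymptotic expansion, to all orders, as a sum over maps from surfaces to $X$, and that the coefficient of a map is the $L^2$-Euler characteristic of its stabilizer in the mapping class group. This extends the formula of Magee and Puder from free groups to surface groups.

As corollaries, we prove the decay rate $n^{1-2\mathrm{cl}(\gamma)}$ predicted by Magee for the Atiyah--Bott--Goldman measure, its orthogonal and symplectic analogs, and a central limit theorem for traces.

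We also settle the question of convergence. For free groups we find the sharp range of $n$, correcting the one previously stated. For closed surfaces the series can diverge for every $n$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a closed connected surface with $\chi(X)<0$, and write
\[
\Gamma=\pi_1(X)=\langle x_1,\ldots,x_r\mid R\rangle,\qquad r=2-\chi(X),
\]
where $R=[x_1,x_2]\cdots[x_{r-1},x_r]$ if $X$ is orientable and $R=x_1^2\cdots x_r^2$ otherwise. Let $G(n)$ be one of $\OO(n)$, $\SU(n)$ and $\Sp(n)\subset\UU(2n)$. Let $p_t$ be the heat kernel of the identity component of $G(n)$, extended by zero, and let $dg$ denote Haar probability measure. As $t\downarrow0$, the normalizations of the measures $p_t(R(g))\,dg$ on $G(n)^r$ converge to a probability measure $\mu_n$ on $\mathrm{Hom}(\Gamma,G(n))$. (We verify this for large $n$ in Proposition \ref{prop:trunc}.) For orientable $X$ and $G=\SU$, this is the Atiyah--Bott--Goldman measure, by a theorem of Sengupta \cite{Se}. Given $\gl\in\Gamma$, we study
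\[
\Tr^G_{\gl}(n)=\int\tr\phi(\gamma_1)\cdots\tr\phi(\gamma_\ell)\,d\mu_n(\phi).
\]

If $\Gamma$ is replaced by a free group and $\mu_n$ by Haar measure, these integrals are described by theorems of Magee and Puder \cite{MP1,MP2}. They are rational in $n$ for large $n$, and their Laurent coefficients are sums of $L^2$-Euler characteristics of subgroups of mapping class groups.

For closed surfaces much less has been established. For orientable $X$ and $G=\SU$, Magee proved that $\Tr^{\SU}_\gamma(n)$ has an asymptotic expansion in $n^{-1}$ \cite{M1} and is bounded when $\gamma\ne1$ \cite{M2}. In \cite[\S1.2]{M2} he raised the problem of understanding the coefficients, and guessed that the rate of decay is governed by commutator length. Recently, Dahlqvist \cite{Da} proved that $n^{-1}\tr\phi(\gamma)\to0$ in $L^2$ in the same setting. \emph{The goal of this paper is to identify all the coefficients, for all three families of groups and every $X$.}

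\subsection{The main theorem}

The following notions are those of \cite{MP1,MP2}, with $X$ in place of a wedge of circles.

\begin{defn}
Fix loops in $X$ representing $\gl$. An \emph{admissible map} is a pair $(\Sigma,f)$, where $\Sigma$ is a compact surface with no closed components and with $\ell$ ordered, parametrized boundary circles, and $f:\Sigma\to X$ restricts on them to the given loops. Two admissible maps are \emph{equivalent} if they differ by a diffeomorphism respecting the boundary parametrizations and a homotopy relative to the boundary.

We write $\Sur^*(\gl)$ for the set of equivalence classes. The subset $\Sur(\gl)$ consists of the classes for which $\Sigma$ has an orientation inducing that of every boundary circle. The group $\MCG(f)$ is the stabilizer of the relative homotopy class of $f$ in the mapping class group of $\Sigma$ (which fixes $\partial\Sigma$ pointwise).
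\end{defn}

Changing the loops by homotopies changes neither the surfaces nor the groups that occur. We write $\ec$ for the $L^2$-Euler characteristic; see \S\ref{sec:l2}. A trivial $\gamma_j$ only multiplies the integral by $\tr(1)$, so we assume that all $\gamma_j\neq1$.

\begin{thm}\label{thm:main}
Let $X$ be a closed surface with $\chi(X)<0$, and let $\gl\in\Gamma\setminus\{1\}$.
\begin{enumerate}
\item For every admissible map, the $L^2$-Betti numbers of $\MCG(f)$ have a finite sum. For every $k\in\Z$, this sum is zero for all but finitely many classes with $\chi(\Sigma)=k$.
\item As $n\to\infty$,
\begin{align}
\Tr^{\OO}_{\gl}(n)&\sim\sum_{[(\Sigma,f)]\in\Sur^*(\gl)}(n-1)^{\chi(\Sigma)}\,\ec(\MCG(f)),\label{eq:O}\\
\Tr^{\Sp}_{\gl}(n)&\sim(-1)^\ell\sum_{[(\Sigma,f)]\in\Sur^*(\gl)}(-2n-1)^{\chi(\Sigma)}\,\ec(\MCG(f)),\label{eq:Sp}\\
\Tr^{\SU}_{\gl}(n)&\sim\sum_{[(\Sigma,f)]\in\Sur(\gl)}n^{\chi(\Sigma)}\,\ec(\MCG(f)).\label{eq:SU}
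\end{align}
Here $\sim$ means that for every $M$, the terms with $\chi(\Sigma)>-M$ give the left hand side up to $O(n^{-M})$.
\end{enumerate}
\end{thm}

\begin{rem}
Together with \cite{MP1,MP2}, this covers every compact surface of negative Euler characteristic. The hypothesis on $\chi(X)$ cannot be removed. If $X$ is a torus or a Klein bottle and $\gamma\ne1$ lies in a subgroup $\Z^2$, then $\Sur(\gamma,\gamma^{-1})$ contains infinitely many annuli, each with trivial $\MCG(f)$.
\end{rem}

The next theorem says when the series \eqref{eq:O} converges. For words $w_1,\ldots,w_\ell$ in a free group, let $2L_x$ be the total number of occurrences of $x^{\pm1}$ and let $L=\max_xL_x$. (If some $2L_x$ is odd, both sides of \eqref{eq:O} vanish.)

\begin{thm}\label{thm:range}\leavevmode
\begin{enumerate}
\item For nontrivial words in a free group, the series \eqref{eq:O} converges absolutely to $\Tr^{\OO}_{w_1,\ldots,w_\ell}(n)$ whenever $n>2L$. This is sharp for every $L\ge2$: if $\ell=L$ and $w_1=\cdots=w_L=x^2y^2$, the series diverges for $2\le n\le2L$.
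\item If $X$ is closed and orientable, the series \eqref{eq:O} for $(\gamma_1,\gamma_2)=(x_1,x_1)$ diverges for every $n\ge2$.
\end{enumerate}
The divergence persists when terms with equal $\chi(\Sigma)$ are collected.
\end{thm}

\begin{rem}
The range stated in \cite[Thm.~1.5]{MP2} is $n>L/\log2$, which by Part 1 is too large. This can be seen in Table 1 of that paper: the example with $L=3$ has a pole at $n=-4$, so its series diverges at $n=5$. The identity of Laurent series in \cite{MP2} is not affected, and we rely on it. Part 2 shows that Theorem \ref{thm:main} cannot be upgraded to a convergent expansion.
\end{rem}

\subsection{Consequences of the main theorem}

Let $\mathrm{cl}(\gamma)$, resp.\ $\mathrm{sql}(\gamma)$, be the least number of commutators, resp.\ squares, in $\Gamma$ with product $\gamma$, or $\infty$ if there is no such product.

\begin{cor}\label{cor:decay}
For $\gamma\ne1$,
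\[
\Tr^{\SU}_\gamma(n)=O\big(n^{1-2\mathrm{cl}(\gamma)}\big),\qquad
\Tr^{\OO}_\gamma(n),\ \Tr^{\Sp}_\gamma(n)=O\big(n^{1-\min(\mathrm{sql}(\gamma),2\mathrm{cl}(\gamma))}\big).
\]
An exponent $-\infty$ means decay faster than every power of $n$.
\end{cor}

The first estimate is the one guessed in \cite[\S1.2]{M2}. As for free groups, we make no claim that these bounds are always attained. The constant terms in Theorem \ref{thm:main} give the fluctuations of the traces.

\begin{cor}\label{cor:clt}
Suppose that $\gamma_1,\ldots,\gamma_k\neq1$ are not proper powers, and that $\gamma_i$ is not conjugate to $\gamma_j^{\pm1}$ for $i\ne j$. Then the variables $\tr\phi(\gamma_i^q)$, for $i\le k$ and $q\ge1$, converge in joint distribution to independent Gaussians of variance $q$. For $\SU$ these are centered complex Gaussians. For $\OO$ and $\Sp$ they are real, with mean $0$ for odd $q$, and mean $1$ and $-1$ respectively for even $q$.
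\end{cor}

\subsection{The method, and related work}

We cut $X$ along a separating curve $c$. Parseval's identity in the holonomy of $c$ expresses our integral through integrals over free groups and the inverse of a Gram matrix. Expanding the inverse gives an alternating sum over surfaces that are sliced along preimages of parallel copies of $c$. The slicings of a fixed $(\Sigma,f)$ are the simplices of a contractible complex $\PP$, which is modeled on the complex of transverse maps of \cite{MP1,MP2}.

The new difficulty is that a slice can wind around $c$ arbitrarily many times. The Gram matrix is therefore infinite, and the number of orbits of simplices that contribute to the Euler characteristic can be infinite as well. Our key result, Theorem \ref{thm:contr}, is that the subcomplex where the winding is at most $D$ is \emph{already contractible} once $D$ exceeds a linear function of $|\chi(\Sigma)|$. This cutoff corresponds exactly to a cutoff in the expansion of $\mu_n$ into characters.

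That two-dimensional Yang--Mills theory should be a sum over maps to $X$ goes back to Gross and Taylor \cite{GT}; see \cite{NRS} for $\OO$ and $\Sp$. Cordes, Moore and Ramgoolam \cite{CMR} interpreted coefficients of the zero-area partition function as Euler characteristics of spaces of branched covers. Recent exact formulas for Wilson loops, as sums over highest weights or over decorated surfaces, appear in \cite{Le,Lem,Da}.

We borrow several ideas. The truncation of the character expansion is due to Magee \cite{M1} for $\SU(n)$, and Dahlqvist \cite{Da} gave another proof using spin networks. Our version is close in spirit to the latter, and uses the dimension estimate of \cite{GLM}. Wick ordering of power sums appears in \cite{GT,Da}. Resolving a space by regular values is a standard device in the study of moduli of manifolds, and our surgery along arcs is in the tradition of Hatcher \cite{Ha}. The proof of Theorem \ref{thm:range}(1) lifts to surfaces the Jucys--Murphy factorization of \cite{ZJ,Mat}.

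\subsection{Notation and paper organization}

We write $V$ for the defining representation of $G(n)$, and $d_\rho,\chi_\rho$ for the dimension and character of an irreducible representation $\rho$. We set $N=n-1$ and identify rational functions of $n$ with their expansions in $\Q((N^{-1}))$. Numbered references to \cite{MP2} follow the arXiv version.

Section \ref{sec:maps} recalls the results we use. Section \ref{sec:series} derives a combinatorial series for $\Tr^{\OO}$. Section \ref{sec:complex} constructs $\PP$ and proves the contractibility theorem. Section \ref{sec:action} completes the proof of Theorem \ref{thm:main}, and Section \ref{sec:rest} proves the corollaries and Theorem \ref{thm:range}.

\section{Maps on surfaces and $L^2$-invariants}\label{sec:maps}

\subsection{$L^2$-invariants}\label{sec:l2}

For a countable group $H$, let $h(H)=\sum_pb_p^{(2)}(H)$. If this is finite, put $\ec(H)=\sum_p(-1)^pb^{(2)}_p(H)$. We call $H$ \emph{$L^2$-acyclic} if $h(H)=0$. We use three facts from \cite[Thms.~6.54, 7.2]{Lu}. Both $h$ and $\ec$ are multiplicative on direct products. Both are multiplied by the index on passing to a subgroup of finite index. A group with an infinite abelian normal subgroup is $L^2$-acyclic.

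\begin{lem}\label{lem:EP}
Let $H$ act on a poset with contractible order complex, and suppose that $\sum h(H_\sigma)<\infty$, where the sum is over orbits of simplices and $H_\sigma$ is the stabilizer. Then $h(H)\le\sum h(H_\sigma)$ and $\ec(H)=\sum(-1)^{\dim\sigma}\ec(H_\sigma)$.
\end{lem}

\begin{proof}
Stabilizers fix their simplices pointwise. So there is a spectral sequence with $E^1_{pq}=\bigoplus_{\dim\sigma=p}H_q(H_\sigma;\mathcal N(H))$ converging to $H_{p+q}(H;\mathcal N(H))$, where $\mathcal N(H)$ is the group von Neumann algebra. Von Neumann dimension is additive and invariant under induction \cite[Thms.~6.7, 6.29]{Lu}. Hence $E^1_{pq}$ has dimension $\sum b_q^{(2)}(H_\sigma)$, and both claims follow.
\end{proof}

\subsection{The formula for free groups}

\begin{thm}[Magee--Puder]\label{thm:MP}
Let $w_1,\ldots,w_\ell$ lie in a free group of finite rank, and consider admissible maps to an aspherical space with this fundamental group. Then Theorem \ref{thm:main}(1) holds. For large $n$, the Haar integrals $\Tr^{\OO}_{w_1,\ldots,w_\ell}(n)$ and $\Tr^{\UU}_{w_1,\ldots,w_\ell}(n)$ are rational functions of $n$, whose expansions at infinity are the series \eqref{eq:O} and \eqref{eq:SU}. As rational functions, $\Tr^{\Sp}_{w_1,\ldots,w_\ell}(n)=(-1)^\ell\,\Tr^{\OO}_{w_1,\ldots,w_\ell}(-2n)$.
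\end{thm}

See \cite[Thm.~1.7]{MP1} and \cite[Thms.~1.2, 1.5]{MP2}. The first assertion is established in \cite[\S5.2]{MP2}. There $\MCG(f)$ acts on a contractible complex with trivial or $L^2$-acyclic stabilizers, and the number of free orbits, summed over all classes with a given $\chi(\Sigma)$, is finite.

Trivial words are allowed here. Indeed, consider a component with a nullhomotopic boundary loop. If it is not a disc or a M\"obius band, the twist about that loop is a central element of infinite order in $\MCG(f)$, which is then $L^2$-acyclic. The disc and the M\"obius band contribute $N+1=\tr(1)$ together. In the oriented case the disc alone contributes $n$.

\section{A combinatorial series for $\Tr^G_{\gl}(n)$}\label{sec:series}

\subsection{Truncating the character expansion}

For a function $F$ on $G(n)^r$, put
\[
I_\rho(F)=d_\rho\int F(g)\chi_\rho(R(g))\,dg.
\]

\begin{lem}\label{lem:int}
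If $F$ is a product of $k$ entries of the matrices $g_i$ and their complex conjugates, then $|I_\rho(F)|\le(2n)^kd_\rho^{\chi(X)}$.
\end{lem}

\begin{proof}
Write $F=\prod_i\langle\tau_i(g_i)\xi_i,\eta_i\rangle$, where $\xi_i,\eta_i$ are unit vectors in unitary representations $\tau_i$ with $\prod\dim\tau_i\le(2n)^k$. Fix $i$ and drop it from the notation. Let $\rho'$ be $\rho$ or $\bar\rho$. Decompose the $\rho'$-isotypic part of $\tau\otimes\rho$ orthogonally by isometric embeddings $\iota_s$ of $\rho'$. There are at most $\dim\tau$ of them. By Schur orthogonality,
\[
\int\langle\tau(a)\xi,\eta\rangle\langle\rho(a)u,v\rangle\overline{\langle\rho'(a)u',v'\rangle}\,da
=\frac1{d_\rho}\sum_s\langle A_su,u'\rangle\overline{\langle B_sv,v'\rangle},
\]
where $A_su=\iota_s^*(\xi\otimes u)$ and $B_sv=\iota_s^*(\eta\otimes v)$ have operator norm at most $1$.

Expand $\chi_\rho(R(g))$ in an orthonormal basis, with one index at each corner of the polygon with boundary word $R$. Each generator occurs twice in $R$. The formula applies to it with $\rho'=\rho$ if the two exponents are opposite, and with $\rho'=\bar\rho$ if they agree. It links the two corners at one end of the glued edge by $A_s$, and the two at the other end by $\overline{B_s}$. The glued polygon has a single vertex. So for each choice of the indices $s$, the sum over the corner indices is the trace of a product of matrices of norm at most $1$, and has modulus at most $d_\rho$. Hence $|I_\rho(F)|\le(2n)^kd_\rho^{2-r}$.
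\end{proof}

Let $\mathcal S_D$ be the set of irreducible representations that occur in tensor products of at most $D$ copies of $V$ and $\bar V$. For large $n$, it is indexed by partitions $\lambda$ with $|\lambda|\le D$ (by pairs of partitions of total size at most $D$, for $\SU$). The members of $\mathcal S_j\setminus\mathcal S_{j-1}$ have dimension of order $n^j$.

\begin{lem}\label{lem:zeta}
For every $M$ there is $D$ such that $\sum d_\rho^{-1}=O(n^{-M})$. The sum is over $\rho\notin\mathcal S_D$, and for $G=\OO$ we also omit $\mathcal S_D\otimes\det$.
\end{lem}

\begin{proof}
It suffices to treat the identity component. Let $q$ be its rank, and let $\rho$ have highest weight $\sum a_i\omega_i$. As in \cite{GLM}, Weyl's formula and the inequality of arithmetic and geometric means give
\[
d_\rho\ge\prod_i(1+a_i)^{v_i},\qquad v_i=\sum_\alpha\frac{c_i(\alpha)}{\mathrm{ht}(\alpha)}.
\]
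Here $\alpha$ runs over the positive coroots, and $c_i(\alpha)$ is the coefficient of the $i$th simple coroot. For $i\le q/2$, the coroots $e_j-e_k$ with $j\le i<k\le q$ give $v_i\ge\log\binom qi$. For $\SU(n)$ they give $v_i\ge\log\binom ni$ for every $i$. In the other types, for $i>q/2$, the coroots $e_j+e_k$ with $j<k\le q/2$ give $v_i\ge q/20$ when $q$ is large.

Put $i'=\min(i,n-i)$ for $\SU$, and $i'=i$ otherwise. For fixed $J$ and large $n$ we get $v_i\ge\frac12\min(i',J)\log n$. Taking $J\ge6$ shows that $\sum_\rho d_\rho^{-1/2}\le\prod_i\zeta(v_i/2)$ is bounded in $n$.

Given $J$ and $A$, choose $D\ge2AJ^2$. For $\rho$ in our sum, either some $a_i>A$, or $a_i\geq1$ for some $i$ with $i'>J$. If $J$ and $A$ are large enough, this forces $d_\rho\ge n^{2M}$, and so $d_\rho^{-1}\le n^{-M}d_\rho^{-1/2}$.
\end{proof}

Choose words $w_j$ in $x_1,\ldots,x_r$ representing $\gamma_j$, and define
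\[
I_D=\sum_{\rho\in\mathcal S_D}I_\rho\Big(\prod_j\tr w_j\Big),\qquad Z_D=\sum_{\rho\in\mathcal S_D}I_\rho(1),\qquad Z_{-1}=0.
\]
By Lemma \ref{lem:int}, since $\chi(X)\le-1$,
\begin{equation}\label{eq:Z}
Z_0=1,\qquad Z_j-Z_{j-1}=O(n^{-j}).
\end{equation}

\begin{prop}\label{prop:trunc}
The measure $\mu_n$ exists for large $n$. For every $M$ and all sufficiently large $D$, we have $\Tr^G_{\gl}(n)=I_D/Z_D+O(n^{-M})$.
\end{prop}

\begin{proof}
Up to a constant factor, $p_t=\sum_\rho e^{-t\kappa_\rho}d_\rho\chi_\rho$ with $\kappa_\rho\ge0$. By the two lemmas and dominated convergence, $\int Fp_t(R)\,dg\to\sum_\rho I_\rho(F)$ for every polynomial $F$. For $G=\OO$ we have $I_{\rho\otimes\det}=I_\rho$, because $\det R(g)=1$. Thus the limit for $F=1$ is $1+o(1)$, or $2+o(1)$ for $G=\OO$. Polynomials are dense, so the normalized measures converge weakly, and the limit is supported on $\{R=1\}$. Finally, $\prod\tr w_j$ is a sum of $n^{O(1)}$ monomials of bounded degree, so the two lemmas give the error term.
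\end{proof}

From here until \S\ref{sec:other} we take $G=\OO$.

\subsection{Cutting $X$ along a curve}\label{sec:cutX}

Write $R=R_-^{-1}R_+$, where $R_+$ is the last commutator or the product of the last two squares. There is a corresponding decomposition
\[
X=X_-\cup(c\times[0,1])\cup X_+ ,
\]
where $\chi(X_+)=-1$, the surface $X_-$ is not a disc, and the oriented circle $c$ represents $R_\pm$ in the free group $\F_\pm=\pi_1(X_\pm)$. We call $c\times[0,1]$ the \emph{collar}.

Fix $\theta_0\in c$. Represent the words $w_j\in\F_-*\F_+$ by smooth loops that meet the collar only in full traversals of $\{\theta_0\}\times[0,1]$. We call these traversals \emph{gates}, and number them $1,\ldots,m$. The number $m$ is even.

We use the following tensor notation. Consider a compact $1$-manifold with boundary $\{1,\ldots,m\}$, whose components are labeled by orthogonal matrices. It defines a vector in $V^{\otimes m}$. An arc from $a$ to $b$ labeled $U$ contributes $\sum U_{ij}v_i\otimes v_j$ in the factors $a,b$, where $(v_i)$ is the standard basis, and a circle labeled $U$ contributes $\tr U$. Reversing a component and inverting its label changes nothing. The inner product of two such vectors is the product of the traces along the circles obtained by gluing the two manifolds. In particular, the parts of our loops in $X_\pm$ define vectors $\Phi_\pm(g)$, depending only on the generators of $\F_\pm$, with
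\[
\prod_j\tr w_j(g)=\langle\Phi_-(g),\Phi_+(g)\rangle.
\]

\begin{defn}
A \emph{state} $e$ consists of a perfect matching of $\{1,\ldots,m\}$, an integer $k$ for each pair $a<b$ of the matching, and a finite multiset of positive integers $k$. We view $e$ as a $1$-manifold mapped to $c$. It has an arc based at $\theta_0$ with winding number $k$ for each pair, and a circle covering $c$ with degree $k$ for each member of the multiset. The \emph{degree} $\deg e$ is the sum of all the $|k|$.

If $e$ has $m_k$ circles of degree $k$, put $\Aut(e)=\prod_k(\Z/k)\wr S_{m_k}$. This is the group of symmetries of the circles over $c$.
\end{defn}

Labeling each component by $U^k$ turns $e$ into a function $e(U)\in V^{\otimes m}$ of $U\in\OO(n)$. Let $\mathcal H_D$ be the space of polynomial maps $\OO(n)\to V^{\otimes m}$ of degree at most $D$ that are equivariant for conjugation. By the first fundamental theorem of invariant theory, $\mathcal H_D$ is spanned by the states of degree at most $D$.

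Suppose that $e$ is part of the boundary of a surface mapped to $X_-$, to $X_+$ or to the collar. A \emph{fold} on $e$ is a component of the surface which is an annulus bounded by two circles of $e$, or a M\"obius band bounded by one circle of $e$, and whose map is homotopic relative to the boundary into the copy of $c$ to which $e$ maps. Two circles of degrees $k,k'$ bound $k\delta_{kk'}$ classes of folds. One circle bounds one class if its degree is even, and none otherwise. A fold has $\chi=0$ and trivial $\MCG(f)$.

Define the Wick ordered state
\[
\hat e=\sum(-1)^{\#\text{folds}}\,(e\text{ with the boundary circles of the folds deleted}),
\]
where the sum is over all collections of folds with disjoint boundaries. As $\hat e-e$ has lower degree, the $\hat e$ with $\deg e\le D$ also span $\mathcal H_D$.

A \emph{piece} is an equivalence class of admissible maps, with no folds on its states, of one of the following kinds.
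\begin{itemize}
\item A \emph{negative}, resp.\ \emph{positive}, piece on $e$ maps to $X_-$, resp.\ $X_+$. Its boundary is the union of $e$ with the part of our loops in that subsurface.
\item A \emph{middle} piece from $e$ to $e'$ maps to the collar. Its boundary is the union of $e$ at the bottom, $e'$ at the top, and the $m$ gates.
\end{itemize}
For a piece $S$, let $\MCG[S]$ be the stabilizer of its map, and put $\ec[S]=\ec(\MCG[S])$. Theorem \ref{thm:MP} for $\F_\pm$ and for $\Z$, together with inclusion--exclusion on the folds, gives
\begin{align}
a_\pm(e)&:=\int\langle\Phi_\pm(g),\hat e(R_\pm(g))\rangle\,dg=\sum_{S_\pm\text{ on }e}N^{\chi(S_\pm)}\ec[S_\pm],\label{eq:a}\\
K(e,e')&:=\int\langle\hat e(U),\hat e'(U)\rangle\,dU=\sum_{A\text{ from }e\text{ to }e'}N^{\chi(A)}\ec[A].\label{eq:K}
\end{align}

\begin{lem}\label{lem:prod}
Every piece has $\chi\le m/2$. A middle piece has $\chi=m/2$ if and only if it is a product cobordism. There are $\delta_{ee'}|\Aut(e)|$ products from $e$ to $e'$, and each has trivial $\MCG$.
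\end{lem}

\begin{proof}
The circles of a state, and those of our loops that miss the collar, are not nullhomotopic. So each disc component contains an arc of $e$, and there are at most $m/2$ discs. Suppose that equality holds for a middle piece. Then the discs are $m/2$ rectangles joining the arcs of $e$ to those of $e'$. The other components are annuli or M\"obius bands bounded by circles of $e$ and $e'$. Since there are no folds, they are annuli joining $e$ to $e'$. There are $k$ classes of annuli between two circles of degree $k$, which gives the count.
\end{proof}

\subsection{Chains of pieces}

A \emph{framed chain} of length $p\ge0$ consists of states $e_0,\ldots,e_p$, a negative piece on $e_0$, a middle piece from $e_{i-1}$ to $e_i$ that is not a product for each $1\le i\le p$, and a positive piece on $e_p$. Place $e_i$ at a level $c\times\{t_i\}$, with $t_0<\cdots<t_p$, and glue. This gives a surface $\Sigma$ mapped to $X$ and bounded by our loops, possibly with closed components. We have
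\[
\chi(\Sigma)=\sum_{\text{pieces }S}\chi(S)-(p+1)\frac m2.
\]

The group $\prod_i\Aut(e_i)$ acts on framed chains by reparametrizing the circles. A \emph{chain} $\sigma$ is an orbit, and $\Aut(\sigma)$ is the stabilizer of one of its members. Write $p(\sigma)$ for the length and $\chi(\sigma)=\chi(\Sigma)$, and set
\[
\deg\sigma=\max_i\deg e_i,\qquad\omega(\sigma)=\frac1{|\Aut(\sigma)|}\prod_{\text{pieces }S}\ec[S].
\]
Lemma \ref{lem:prod} gives $\chi(\sigma)\le m/2-p(\sigma)$, and bounds the Euler characteristic of each piece in terms of $\chi(\sigma)$. With Theorem \ref{thm:MP}, this yields:
\begin{equation}\label{eq:finite}
\parbox{0.8\textwidth}{for all $D$ and $k$, only finitely many chains have $\deg\sigma\le D$, $\chi(\sigma)=k$, and no piece with $L^2$-acyclic $\MCG[S]$.}
\end{equation}

\begin{prop}\label{prop:chains}
$\displaystyle I_D=\sum_{\deg\sigma\le D}(-1)^{p(\sigma)}N^{\chi(\sigma)}\omega(\sigma)$.
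\end{prop}

\begin{proof}
The function $\Pi(U,U')=\sum_{\rho\in\mathcal S_D}d_\rho\chi_\rho(U^{-1}U')$ is the kernel of the orthogonal projection onto polynomials of degree at most $D$. So the functions
\[
\Psi_\pm(U)=\int\Phi_\pm(g)\,\Pi(R_\pm(g),U)\,dg
\]
lie in $\mathcal H_D$. They satisfy $\langle\Psi_\pm,\hat e\rangle_{L^2}=a_\pm(e)$ for $\deg e\le D$, and $\langle\Psi_-,\Psi_+\rangle_{L^2}=I_D$.

Restrict $K$ to the finitely many states of degree at most $D$. By Lemma \ref{lem:prod}, $K=N^{m/2}(\Delta+E)$, where $\Delta$ is diagonal with entries $|\Aut(e)|$, and $E=O(N^{-1})$ collects the middle pieces that are not products. So the $\hat e$ form a basis of $\mathcal H_D$ for large $n$, and
\[
I_D=a_-^TK^{-1}a_+=N^{-m/2}\sum_{p\ge0}(-1)^pa_-^T\Delta^{-1}(E\Delta^{-1})^pa_+ .
\]
Substitute \eqref{eq:a} and \eqref{eq:K}, and group the framed chains into orbits.
\end{proof}

\subsection{Removing the closed components}

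Call a chain \emph{open} if its glued surface has no closed components. Let $J_D$ be the part of the sum in Proposition \ref{prop:chains} that comes from open chains.

\begin{prop}\label{prop:factor}
$I_D=\sum_{j=0}^D(Z_j-Z_{j-1})J_{D-j}$.
\end{prop}

\begin{proof}
Split a chain into the components of its glued surface that have boundary and those that are closed. In each part, delete the middle pieces that are products. This gives an open chain $\sigma$, of length $p$ say, and a chain $\tau$ for the empty family of loops, of length $q$.

The chains giving a fixed pair $(\sigma,\tau)$ correspond to lattice paths from $(0,0)$ to $(p,q)$ with steps $(1,0)$, $(0,1)$ and $(1,1)$. Inserting a product changes neither $\chi$, nor $\prod\ec[S]$, nor the automorphism group. So all these chains have Euler characteristic $\chi(\sigma)+\chi(\tau)$ and weight $\omega(\sigma)\omega(\tau)$. The state at a vertex $(i,j)$ has degree $\alpha_i+\beta_j$, where $\alpha_i$ and $\beta_j$ are the degrees of the states of $\sigma$ and $\tau$.

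Paths with $k$ steps index the open $k$-simplices in the interior of the staircase triangulation of a product of a $p$-simplex and a $q$-simplex. Let $u$ be the affine function on this product with values $\alpha_i+\beta_j$ at the vertices. Take a relatively open convex polytope of dimension $k$, with $u$ integral at its vertices, and intersect it with $\{u\le D+\frac12\}$. The result has compactly supported Euler characteristic $(-1)^k$ if $u\le D$ at all the vertices, and $0$ otherwise. Apply this to the open simplices and to their union. It follows that the sum of $(-1)^k$ over the paths on which all degrees are at most $D$ equals $(-1)^{p+q}$ if $\deg\sigma+\deg\tau\le D$, and $0$ otherwise.

Finally, by Proposition \ref{prop:chains} with $\ell=0$, the chains $\tau$ of degree exactly $j$ sum to $Z_j-Z_{j-1}$.
\end{proof}

\section{The complex of cuts}\label{sec:complex}

Fix an admissible map $(\Sigma,f)$ for the loops of \S\ref{sec:cutX}, and regard the gates as segments of $\partial\Sigma$. No component of $\Sigma$ is a disc, since all $\gamma_j\ne1$. Let $\tilde X$ be the universal cover of $X$. Let $\tilde\Sigma\to\Sigma$ be its pullback by $f$, with the $\Gamma$-equivariant map $\tilde f:\tilde\Sigma\to\tilde X$. Let $T$ be the Bass--Serre tree. Its \emph{negative} and \emph{positive} vertices are the components of the preimages of $X_-$ and $X_+$ in $\tilde X$, and its edges are the strips over the collar.

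\subsection{Cuts}

\begin{defn}
A \emph{cut} is a compact, properly embedded $1$-manifold $\beta\subset\Sigma$, whose boundary consists of one point in each gate, together with an equivariant labeling of the components of $\tilde\Sigma\setminus\tilde\beta$ by vertices of $T$. The labels on the two sides of each component of $\tilde\beta$ must be adjacent. On $\partial\tilde\Sigma$, outside the gates, the labels must be the ones given by $\tilde f$. Isotopies of cuts may slide the endpoints within the gates.
\end{defn}

A cut divides $\Sigma$ into a negative side and a positive side. Each component of $\tilde\beta$ carries an edge of $T$, that is, a lift of the collar. Hence each arc of $\beta$ has a winding number, and each circle has a degree, which may be zero. We let $\deg\beta$ be the sum of their absolute values.

A cut $\beta'$ is \emph{nested above} $\beta$ if it lies on the positive side of $\beta$, its negative side contains that of $\beta$, and the two labels of any point are equal or adjacent. Thus the region between the two cuts is labeled by edges of $T$. A nested sequence of $p+1$ cuts is the same as a labeling by the tree $T_p$, obtained by dividing each edge of $T$ into $p+1$ edges.

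A \emph{fold} of a cut $\beta$ is a component of $\Sigma\setminus\beta$, disjoint from $\partial\Sigma$, which is an annulus or a M\"obius band, and such that all boundary components of any one of its lifts carry the same edge. A cut is \emph{tight} if it has no folds and none of its circles bounds a disc. To \emph{tighten} a cut, repeatedly erase the boundary of an innermost disc or of a fold, and give that region the label of its neighbor. This does not increase the degree.

\begin{lem}\label{lem:tight}
The tightening of a cut is unique up to isotopy. A nested sequence of cuts can be tightened simultaneously, and its members are all tight if and only if the labeling by $T_p$ has no discs bounded by circles and no folds. A nested sequence of tight cuts is determined up to isotopy by the isotopy classes of its members.
\end{lem}

\begin{proof}
Consider a labeling by $T_p$. First erase all the inessential circles. The remaining circles fall into parallel families. Each family lies in an annulus, or in a M\"obius band if its circles bound one. Crossing the universal cover of this annulus or band, we read a path in $T_p$. In the M\"obius case the path is reversed by an element of $\Gamma$, and its midpoint is a vertex. Folds are exactly the backtracks of these paths, and erasing folds reduces each path to the geodesic between its endpoints. This proves uniqueness. A path in $T_p$ is reduced if and only if each of its $p+1$ collapses to $T$ is reduced, which proves the second assertion.

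For the last assertion, take two nested sequences whose members are respectively isotopic. By the usual bigon argument, after an isotopy they have the same arcs, and their circles lie in the same disjoint, pairwise non-parallel annuli and M\"obius bands. Outside these, the labels of each member depend only on its isotopy class. Inside, the labels follow the unique geodesic of $T_p$ between the labels on the two sides.
\end{proof}

Let $\PP=\PP(\Sigma,f)$ be the set of isotopy classes of tight cuts. Write $\beta\le\beta'$ if some representative of $\beta'$ is nested above one of $\beta$. This relation is reflexive and transitive. By Lemma \ref{lem:tight}, two nested tight cuts in the same class cobound a product, and a tight cut lying between them is parallel to both. So $\le$ is a partial order, and tightening is order preserving. Put
\[
\PP_D=\{\beta\in\PP:\deg\beta\le D\}.
\]
We use the same notation for a poset and its order complex.

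Fix a nonseparating proper arc $y$ in $X_+$, missing $\theta_0$ and transverse to our loops. Let $b$ be $\ell+m$ plus the number of intersections of the loops with $y$. This number does not depend on $(\Sigma,f)$. The purpose of this section is to prove:

\begin{thm}\label{thm:contr}
If $D\ge6(b-\chi(\Sigma))$, then $\PP_D$ is contractible.
\end{thm}

\subsection{Spaces of maps}

Give $X$ a smooth metric of nonpositive curvature that is a product on the collar. The induced metric on $c$ can be prescribed arbitrarily. Let $\M$ be the space of smooth equivariant maps $\tilde\Sigma\to\tilde X$ that agree with $\tilde f$ on the boundary. Equivalently, it is the space of smooth maps $\Sigma\to X$ homotopic to $f$ relative to $\partial\Sigma$. It is convex for geodesic homotopy, and so it is contractible.

Call $t\in(0,1)$ \emph{regular} for $g\in\M$ if $g$ is transverse to $c\times\{t\}$. The preimage is then a cut $\beta(g,t)$, which we call a \emph{level} of $g$. Its \emph{length} is the length of its image in $c$, counted with multiplicity.

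\begin{lem}\label{lem:real}
Let $\beta_0\le\cdots\le\beta_p$ in $\PP$ and $0<t_0<\cdots<t_p<1$. The space of $g\in\M$ such that each $t_i$ is regular, and $\beta(g,t_i)$ is tight and in the class $\beta_i$, is weakly contractible. This remains true if we impose either of the following conditions.
\begin{enumerate}
\item[(a)] The map $g$ is a covering on each circle of each of these levels (assuming that all these circles have nonzero degree).
\item[(b)] The level $t_0$ and the restriction of $g$ to it are prescribed, and every other level has length less than a given number exceeding $\mathrm{length}(c)\cdot\max_{i\geq1}\deg\beta_i$.
\end{enumerate}
\end{lem}

\begin{proof}
By isotopy extension, the space is a fiber bundle over the space of nested tight representatives of the $\beta_i$. The base is connected by Lemma \ref{lem:tight}. It is weakly contractible, because in a surface each of whose components has boundary, the space of systems of disjoint arcs with fixed endpoints and essential unparametrized circles has weakly contractible components \cite{ES,Gr}. In case (b), apply this to the complement of the first level.

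The fiber consists of the equivariant maps that take each labeled region and each level to the corresponding part of $\tilde X$, transversally along the levels. These parts of $\tilde X$ are convex, so the fiber is convex. It is nonempty: define $g$ on the levels by geodesics, extend it transversally, and then extend over the regions, whose targets are contractible. Conditions (a) and (b) are convex and are compatible with this construction.
\end{proof}

We use two general facts. Here $\|\cdot\|$ denotes geometric realization.
\begin{enumerate}
\item[(F1)] Let $B$ be a metrizable space, $I_\bullet$ a semi-simplicial set, and $\mathcal X_\bullet\subset B\times I_\bullet$ an open semi-simplicial subspace. If the fiber over every point of $B$ has contractible realization, then $\|\mathcal X_\bullet\|\to B$ is a weak equivalence \cite[Prop.~2.8]{GRW}, \cite[Lem.~2.2]{We}.
\item[(F2)] A map of posets $u:P\to P'$ is a homotopy equivalence if all the preimages $u^{-1}(P'_{\ge x})$ are contractible, or if all the $u^{-1}(P'_{\le x})$ are contractible \cite[Thm.~A]{Qu}.
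\end{enumerate}

\begin{prop}\label{prop:P}
The complex $\PP$ is contractible.
\end{prop}

\begin{proof}
Let $\mathcal X_p$ be the space of tuples $(g;t_0<\cdots<t_p)$ with each $t_i$ regular for $g$. The $t_i$ are given the discrete topology. By Sard's theorem and (F1), $\|\mathcal X_\bullet\|\simeq\M$ is weakly contractible. Tightening the levels defines a continuous map $\|\mathcal X_\bullet\|\to\PP$.

Let $\mathcal X'_\bullet$ be the subspace where all the levels are tight. By Lemma \ref{lem:real}, $\|\mathcal X'_\bullet\|$ is weakly equivalent to the poset $(0,1)\times\PP$, in which $(t,\beta)<(t',\beta')$ when $t<t'$ and $\beta\le\beta'$. The projection of this poset to $\PP$ is an equivalence by (F2), since the preimage of each $\PP_{\le\beta}$ is directed. So $\|\mathcal X'_\bullet\|\to\PP$ is a weak equivalence that factors through a weakly contractible space.
\end{proof}

\subsection{Cuts of large degree}

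Fix a tight cut $\beta$ of degree $d>6(b-\chi(\Sigma))$, and let $S$ be its positive side. Every disc component of the negative side contains an arc of $\beta$, so that side has $\chi\le m/2$. Hence $\chi(S)\ge\chi(\Sigma)$.

Thicken $y$ to a narrow band of parallel arcs $y_z$, $z\in[0,1]$, and extend these vertically through the collar to $c\times\{\frac12\}$. Choose the metric on $c$ so that $z$ is arclength on both ends of the band and $c$ has length $2+\varepsilon$, where $\varepsilon>0$ and $(2+\varepsilon)(d-1)<2d$.

Let $\M_\beta\subset\M$ consist of the maps $g$ for which $\frac12$ is regular, $\beta(g,\frac12)=\beta$, and $g|_\beta$ is a fixed map of the following kind. It is an immersion on the components with nonzero winding number or degree, and is constant at $\theta_0$ on the others. The space $\M_\beta$ is convex and nonempty.

Call $z$ \emph{regular} for $g\in\M_\beta$ if $g|_S$ is transverse to $y_z$. Then $Y_z=(g|_S)^{-1}(y_z)$ is a $1$-manifold with exactly $2d$ endpoints on $\beta$. An arc of $Y_z$ is \emph{returning} if both its endpoints lie on $\beta$ and map to the same end of $y_z$.

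\begin{lem}\label{lem:return}
If $z$ is regular for $g\in\M_\beta$, then $Y_z$ contains a returning arc.
\end{lem}

\begin{proof}
Cut $S$ along the arcs of $Y_z$, ignoring its circles. If $s(P)$ is the number of sides of a region $P$ that come from these arcs, then
\[
\chi(S)=\sum_P\big(\chi(P)-s(P)/2\big).
\]
Call $P$ \emph{inner} if it misses $\partial\Sigma$. At most $b$ regions are not inner.

An inner disc has $s\neq0$, because $\beta$ is tight. It has $s\ne1$, since otherwise $y_z$ could be homotoped into $c$ relative to its endpoints. Call an inner disc with $s=2$ a \emph{rectangle}. Every other inner region contributes at most $-s(P)/6$ to the sum, and a region that is not inner contributes at most $1-s(P)/6$. So at most $6(b-\chi(S))<d$ sides belong to regions other than rectangles.

There are at least $d$ arcs, so some arc $a$ has rectangles on both sides. Glue these two rectangles along $a$; they need not be distinct in $S$. Each of the two sides that lie on $\beta$ now maps to one full turn of $c$. Suppose that $a$ is not returning. Then the other two sides also join different ends of $y_z$, and so $y_z$ conjugates $c$ to $c^{\pm1}$ in $X_+$. This is impossible: since $\chi(X_+)<0$, distinct boundary lines of the universal cover of $X_+$ have stabilizers that intersect trivially.
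\end{proof}

We also need the following inequality. Let $g\in\M_\beta$, let $z$ be regular, and let $\beta'$ be any cut nested above $\beta$ and transverse to $Y_z$. Then
\begin{equation}\label{eq:degineq}
2\deg\beta'\le|\beta'\cap Y_z|.
\end{equation}
Indeed, $c$ has translation length $2$ in the tree dual to the lifts of $y_z$. A component of $\beta'$ with winding number or degree $k$ therefore maps to a path that crosses at least $2|k|$ of these lifts.

\begin{prop}\label{prop:link}
The poset $\mathcal Q=\{\beta'\in\PP:\beta'\ge\beta,\ \deg\beta'<d\}$ is contractible.
\end{prop}

\begin{proof}
We construct a weak equivalence to $\mathcal Q$ and show that it is nullhomotopic.

\emph{Three resolutions.} Let $\mathcal W_p$ be the space of tuples $(g;t_0<\cdots<t_p)$, where $g\in\M_\beta$, each $t_i>\frac12$ is regular, and each $\beta(g,t_i)$ is tight and has length less than $2d$. Such a level has degree less than $d$. By Lemma \ref{lem:real}(b) and the argument of Proposition \ref{prop:P}, taking levels gives a weak equivalence $\|\mathcal W_\bullet\|\to\mathcal Q$.

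Consider pairs $(A,A')$ of finite sets $\emptyset\ne A\subset A'\subset(0,1)$. Order them by $(A,A')\le(A_1,A_1')$ if $A\subset A_1$ and $A'\supset A_1'$. The pairs contained in a given nonempty set form a subdivision of the directed poset of its nonempty finite subsets, so they form a contractible poset. Let $\mathcal Y_q$ be the space of maps $g\in\M_\beta$ together with a chain of $q+1$ pairs consisting of regular values $z$. By (F1), $\|\mathcal Y_\bullet\|\simeq\M_\beta$ is weakly contractible.

Let $\mathcal Z_{p,q}\subset\mathcal W_p\times_{\M_\beta}\mathcal Y_q$ be the subspace where all the $Y_z$ involved are transverse to all the levels involved. By Sard's theorem and (F1), $\|\mathcal Z_{p,\bullet}\|\to\mathcal W_p$ is a weak equivalence for each $p$. So $\|\mathcal Z_{\bullet,\bullet}\|\to\|\mathcal W_\bullet\|$ is a weak equivalence.

\emph{Four cuts.} Let $(g,t,A,A')\in\mathcal Z_{0,0}$. Let $W\subset S$ be the region between $\beta$ and $\beta(g,t)$, and let $W_0\subset W$ be a thin collar of $\beta$. Let $\mathcal N'$ be a thin neighborhood in $S$ of all the returning arcs of $Y_z$ for $z\in A'$. Let $\mathcal N$ be a thinner neighborhood of those with $z\in A$. Define cuts $\kappa_1,\ldots,\kappa_4$ nested above $\beta$ by declaring the regions between them and $\beta$ to be, respectively,
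\[
W,\qquad W_0\cup(W\setminus\mathcal N'),\qquad W_0\cup(W\setminus\mathcal N')\cup\mathcal N,\qquad W_0\cup\mathcal N,
\]
with corners smoothed. We must label these regions by edges of $T$. On $W$ we use the labels given by $g$. A lift of a returning arc maps into a single lift of $y_z$, and both its endpoints go to the same end. So the two endpoints carry the same edge, and we give this label to the neighborhood of the arc. These labels are consistent, since $\mathcal N$ meets $W\setminus\mathcal N'$ nowhere and meets $W_0$ only near the endpoints.

By transversality, the isotopy classes of the $\kappa_i$ are locally constant in $g$ and independent of the thin neighborhoods. They are monotone in $t$ and in $(A,A')$, and after tightening they satisfy
\begin{equation}\label{eq:zigzag}
\kappa_1\ge\kappa_2\le\kappa_3\ge\kappa_4.
\end{equation}

\emph{Their degrees.} The integral of $|\beta(g,t)\cap Y_z|$ over $z\in[0,1]$ is at most the length of the level. So there is a regular $z\notin A'$ with $Y_z$ transverse to $\beta(g,t)$ and meeting it in fewer than $2d$ points. We may take $\mathcal N'$ disjoint from $Y_z$. Then $\kappa_1,\kappa_2,\kappa_3$ meet $Y_z$ in the same points, and they have degree less than $d$ by \eqref{eq:degineq}.

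For $\kappa_4$, take instead $z\in A$. The frontier of $W_0$ meets $Y_z$ in $2d$ points, and adding $\mathcal N$ removes two of them for each returning arc of $Y_z$. By Lemma \ref{lem:return} and \eqref{eq:degineq}, $\deg\kappa_4<d$. This construction uses only a point of $\mathcal Y_0$, so in particular $\mathcal Q\neq\emptyset$.

\emph{Conclusion.} The tightened $\kappa_i$ define four maps $\|\mathcal Z_{\bullet,\bullet}\|\to\mathcal Q$, which are homotopic by \eqref{eq:zigzag}. The first is a weak equivalence. The last factors through $\|\mathcal Y_\bullet\|$, and so it is trivial on homotopy groups and on components.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:contr}]
Let $d>D$, and apply (F2) to the inclusion $\PP_{d-1}\subset\PP_d$. For $\beta\in\PP_d$, the set of elements of $\PP_{d-1}$ above $\beta$ has a least element if $\deg\beta<d$. If $\deg\beta=d$, it is contractible by Proposition \ref{prop:link}. So all the inclusions $\PP_D\subset\PP_{D+1}\subset\cdots$ are homotopy equivalences. Their union $\PP$ is contractible by Proposition \ref{prop:P}.
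\end{proof}

\section{The action of $\MCG(f)$ on the complex of cuts}\label{sec:action}

\subsection{Orbits and stabilizers}

A mapping class lies in $H=\MCG(f)$ exactly when it lifts to an equivariant diffeomorphism of $\tilde\Sigma$ that is the identity on $\partial\tilde\Sigma$. Such a lift is unique. So $H$ acts on $\PP$, preserving the order and the degree. Call a simplex \emph{degenerate} if one of its cuts contains a circle of degree zero.

\begin{lem}\label{lem:null}
The stabilizer of a degenerate simplex is $L^2$-acyclic.
\end{lem}

\begin{proof}
Represent the simplex by nested tight cuts, and consider their circles of degree zero. These are two-sided, disjoint, and nullhomotopic under $f$. None bounds a disc, by tightness, and none is parallel to $\partial\Sigma$, since $\gamma_j\ne1$. Suppose that one bounds a M\"obius band. The core is then nullhomotopic under $f$, because $\Gamma$ is torsion free. So the innermost circle of the same cut in this band bounds a fold, a contradiction.

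By \cite[Prop.~4.4]{St}, the Dehn twists about these circles have infinite order. They lie in $H$ and fix the simplex. The stabilizer permutes them up to inversion, so they generate an infinite abelian normal subgroup of it.
\end{proof}

\begin{lem}\label{lem:orbits}
Cutting along the levels gives a bijection between open chains $\sigma$ of length $p$, and pairs consisting of a class $[(\Sigma,f)]$ and an $H$-orbit of nondegenerate $p$-simplices of $\PP(\Sigma,f)$. It preserves $\chi$ and the maximal degree. The stabilizer $H_\sigma$ of a corresponding simplex contains $\prod_S\MCG[S]$, the product over the pieces of $\sigma$, with index $|\Aut(\sigma)|$.
\end{lem}

\begin{proof}
Given a nondegenerate simplex, let $\mathcal E$ be the weakly contractible space of maps in Lemma \ref{lem:real}(a). Each level of $g\in\mathcal E$ determines a state $e_i$. The identifications of its circles with those of $e_i$, over $c$, form a torsor under $\Aut(e_i)$. Choose such identifications and cut. By Lemma \ref{lem:tight}, the resulting surfaces have no folds, and no middle one is a product. So we obtain a framed chain. Since $\mathcal E$ is connected, its orbit depends only on the simplex, and it is unchanged by equivalences of admissible maps. Gluing is the inverse construction: an open chain gives an admissible map with a strictly increasing sequence of tight cuts.

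For the stabilizer, let $\mathcal D$ be the group of diffeomorphisms of $\Sigma$ that fix $\partial\Sigma$ and whose classes lie in $H_\sigma$. Its components are contractible \cite{ES}, so the homotopy quotient $\mathcal E/\!\!/\mathcal D$ is a $K(H_\sigma,1)$. This quotient is the moduli space of surfaces with a map to $X$ that realize the chain $\sigma$ and are coverings on the circles of the levels.

Adding the identifications of the circles gives a finite covering space. Its component corresponding to one framed chain has degree $|\Aut(\sigma)|$. On this component the circles are parametrized and their maps to $c$ are fixed. Parametrizing the arcs, fixing their maps to $c$, and choosing collars are all contractible choices. Cutting therefore identifies the component, up to weak equivalence, with the product over the pieces $S$ of the homotopy quotients
\[
\{\text{maps in the class of $S$ with the given boundary values}\}/\!\!/\mathrm{Diff}(S,\partial S).
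\]
The targets are aspherical and every component of $S$ has boundary, so these spaces of maps have contractible components. Each factor is thus a $K(\MCG[S],1)$. Comparing fundamental groups finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} for $\OO(n)$}

Fix $k\in\Z$ and $D\ge6(b-k)$. For every class $[(\Sigma,f)]$ with $\chi(\Sigma)=k$, the complex $\PP_D(\Sigma,f)$ is contractible by Theorem \ref{thm:contr}. By Lemmas \ref{lem:null} and \ref{lem:orbits}, a simplex stabilizer is either $L^2$-acyclic or belongs to an open chain $\sigma$, in which case
\[
h(H_\sigma)=\frac{\prod_Sh(\MCG[S])}{|\Aut(\sigma)|}<\infty,\qquad\ec(H_\sigma)=\omega(\sigma).
\]
By \eqref{eq:finite}, only finitely many orbits have $h(H_\sigma)\ne0$, even when all classes with $\chi(\Sigma)=k$ are taken together. Lemma \ref{lem:EP} now gives Part 1 of the theorem, and also
\[
\sum_{[(\Sigma,f)]:\ \chi(\Sigma)=k}\ec(\MCG(f))=\sum_{\substack{\sigma\text{ open}\\ \chi(\sigma)=k,\ \deg\sigma\le D}}(-1)^{p(\sigma)}\omega(\sigma).
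\]
The right hand side is the coefficient of $N^k$ in $J_D$. Therefore $J_D$ converges in $\Q((N^{-1}))$, as $D\to\infty$, to the series $J_\infty$ on the right of \eqref{eq:O}.

By Proposition \ref{prop:factor},
\[
\frac{I_D}{Z_D}-J_\infty=\frac1{Z_D}\sum_{j=0}^D(Z_j-Z_{j-1})(J_{D-j}-J_\infty).
\]
All the $J_d$ have degree at most $m/2$ in $N$. By \eqref{eq:Z}, the right hand side tends to $0$ in $\Q((N^{-1}))$. So, given $M$, the rational function $I_D/Z_D$ agrees with $J_\infty$ up to $O(N^{-M})$ for all large $D$. Proposition \ref{prop:trunc} gives \eqref{eq:O}.\qed

\subsection{The groups $\Sp(n)$ and $\SU(n)$}\label{sec:other}

\begin{proof}[Proof of \eqref{eq:Sp}]
For fixed $\lambda$ and large $n$, the characters of $\OO(n)$ and $\Sp(n)$ indexed by $\lambda$ are universal polynomials $o_\lambda(\mathbf p)$ and $sp_\lambda(\mathbf p)$ in $\mathbf p=(\tr U,\tr U^2,\ldots)$. They satisfy $sp_{\lambda'}(\mathbf p)=(-1)^{|\lambda|}o_\lambda(-\mathbf p)$, where $\lambda'$ is the transposed partition \cite{KT}. Evaluating at the identity gives $d^{\Sp}_{\lambda'}(n)=(-1)^{|\lambda|}d_\lambda^{\OO}(-2n)$.

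Hence $\sum_{\mathcal S_D}d_\rho\chi_\rho$ for $\Sp(n)$ is obtained from the same polynomial for $\OO(n)$ by the substitution $(n,\mathbf p)\mapsto(-2n,-\mathbf p)$. Apply the last assertion of Theorem \ref{thm:MP} to each monomial. We get $I_D^{\Sp}(n)=(-1)^\ell I_D^{\OO}(-2n)$ and $Z_D^{\Sp}(n)=Z_D^{\OO}(-2n)$. Now use the convergence $I^{\OO}_D/Z^{\OO}_D\to J_\infty$ and Proposition \ref{prop:trunc}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:SU}]
For fixed $D$ and large $n$, the integrals in $I_D$ and $Z_D$ may be taken over $\UU(n)^r$. Indeed, the integrands are fixed linear combinations of products of traces of words. Each product is either invariant under multiplying the $g_i$ by scalars, or has integral zero over both groups.

We repeat the proof of \eqref{eq:O} with $N=n$, with the unitary case of Theorem \ref{thm:MP}, and with all surfaces and states oriented. The changes are as follows.
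\begin{itemize}
\item Each gate has a sign, given by its direction. The space $V^{\otimes m}$ is replaced by the corresponding product of $m/2$ copies of $V$ and $m/2$ copies of $\bar V$.
\item The arcs of a state join gates of opposite signs. Its circles have degrees $k\in\Z\setminus\{0\}$, and $\Aut(e)=\prod_k(\Z/|k|)\wr S_{m_k}$.
\item The inner product is Hermitian. Complex conjugation reverses the orientation of a state, so each state appears with opposite orientations in the two pieces that it bounds.
\item The folds are the $|k|$ annuli between circles of degrees $k$ and $-k$.
\end{itemize}
The states of degree at most $D$ span the equivariant polynomials of total degree at most $D$ in $U$ and $\bar U$, by the first fundamental theorem for $\UU(n)$. Lemma \ref{lem:prod} and Propositions \ref{prop:chains} and \ref{prop:factor} then hold with the same proofs. Section \ref{sec:complex} applies as it stands. A cut of an oriented surface is oriented as the boundary of its negative side, so Lemma \ref{lem:orbits} matches the oriented open chains with orbits of simplices for the classes in $\Sur(\gl)$. The rest of the proof is unchanged.
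\end{proof}

\section{Remaining proofs and some examples}\label{sec:rest}

\subsection{Proof of Corollaries \ref{cor:decay} and \ref{cor:clt}}

\begin{proof}[Proof of Corollary \ref{cor:decay}]
An admissible surface for $\gamma$ is connected and has one boundary circle. If it is orientable of genus $g$, then $\chi=1-2g$ and $\gamma$ is a product of $g$ commutators. If it is non-orientable of genus $s$, then $\chi=1-s$ and $\gamma$ is a product of $s$ squares. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:clt}]
An admissible surface has no disc components. So by Theorem \ref{thm:main}, each joint moment converges to the contribution of the surfaces whose components are annuli and M\"obius bands.

In $\Gamma$, the centralizer of $\gamma_i^q$ is $\langle\gamma_i\rangle$, roots are unique, and no nontrivial element is conjugate to its inverse. An annulus between $\gamma_i^q$ and $\gamma_j^{\pm q'}$ therefore requires $i=j$ and $q=q'$. Its map is determined by a conjugating element. These elements form a coset of $\langle\gamma_i\rangle$, on which the Dehn twist acts as multiplication by $\gamma_i^{q}$. So there are $q$ classes, each with trivial $\MCG(f)$. They are oriented compatibly with the boundary exactly when the exponents have opposite signs.

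A M\"obius band bounding $\gamma_i^q$ corresponds to a square root. So there is one class if $q$ is even and none otherwise, and the mapping class group of a M\"obius band is trivial. By Wick's formula, with the sign $(-1)^\ell$ for $\Sp$, the limiting moments are those of the stated Gaussians. These determine the distribution.
\end{proof}

\subsection{The range of convergence for free groups}

\begin{proof}[Proof of Theorem \ref{thm:range}(1)]
Let $\mathfrak m,\mathfrak m'$ be perfect matchings of $\{1,\ldots,2L\}$. A \emph{cobordism} from $\mathfrak m$ to $\mathfrak m'$ is a compact surface $C$ with no closed components, bounded by the arcs of $\mathfrak m$, the arcs of $\mathfrak m'$ and $2L$ vertical segments, taken up to diffeomorphism relative to the boundary. We compose cobordisms from left to right by gluing. The height $\mathrm{ht}(C)=L-\chi(C)\ge0$ is additive, and vanishes only on the identities. Formal sums of cobordisms thus form an algebra, which is complete for the filtration by height. For $N>0$, the possibly infinite norm
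\[
\Big\|\sum a_CC\Big\|=\max_{\mathfrak m}\sum_{C\text{ starting at }\mathfrak m}|a_C|N^{-\mathrm{ht}(C)}
\]
is submultiplicative.

Let $\G_L$ be the sum of all cobordisms whose components are discs or M\"obius bands. Its inverse is $\sum_{\kappa\ge0}(-1)^\kappa(\G_L-1)^\kappa$. By \cite[Thm.~3.16]{MP2}, $\ec(\MCG(f))$ counts, with sign $(-1)^{\sum\kappa_x}$, the following ways of constructing $(\Sigma,f)$. For each generator $x$, choose $\kappa_x\ge0$ composable terms of $\G_{L_x}-1$, starting at some matching. Map their composite to an interval in the circle $x$, attaching it to the $2L_x$ occurrences of $x^{\pm1}$. Then fill each remaining circle with a disc or a M\"obius band.

Since an interval is contractible, the class of $(\Sigma,f)$ depends only on the composites and on the final filling. So we may first cancel terms within each $\G_{L_x}^{-1}$. The number of final fillings is bounded, and therefore the series converges absolutely whenever $\|\G_{L_x}^{-1}\|<\infty$ for all $x$.

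Let $\G'_L$ be the sum of the terms of $\G_L$ in which the component containing the segment $2L$ is a rectangle. It is block diagonal, according to the partner of $2L$, and each block is a copy of $\G_{L-1}$. Let $Y_L$ be the sum, over all starting matchings, of the following $2L-1$ cobordisms of height one. One is the identity with a cross-cap on the rectangle containing $2L$. The other $2L-2$ are the saddles that reconnect the pair containing $2L$ with another pair. We claim that
\begin{equation}\label{eq:JM}
\G_L=\G'_L(1+Y_L).
\end{equation}

To see this, take a term of $\G_L$ from $\mathfrak m$ to $\mathfrak m'$, and let $i$ be the partner of $2L$ in $\mathfrak m$. If $i$ is also its partner in $\mathfrak m'$, the term arises exactly once, from $1$ or from the cross-cap. Otherwise $\mathfrak m'$ contains pairs $\{2L,a\}$ and $\{i,a'\}$. The term then arises exactly once, from the saddle that starts at the matching with pairs $\{2L,i\}$ and $\{a,a'\}$ instead. This saddle forms the boundary connected sum of the rectangle with the disc or M\"obius band containing the arc $\{a,a'\}$. Every term on the right of \eqref{eq:JM} is of one of these forms, which proves the claim.

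Since $\|Y_L\|=(2L-1)/N$, induction gives
\[
\|\G_L^{-1}\|\le\prod_{i=1}^L\Big(1-\frac{2i-1}N\Big)^{-1}\qquad\text{for }N>2L-1.
\]
So the series converges absolutely for $n>2L$. It is the expansion of a rational function that equals $\Tr^{\OO}_{w_1,\ldots,w_\ell}(n)$ for $n\ge L$ \cite[Cor.~3.5]{MP2}, and so this is its sum.

For sharpness we use the dimension formula of El Samra and King \cite{EK}. For fixed $\lambda$ and large $n$,
\begin{equation}\label{eq:dim}
d_\lambda=H_\lambda^{-1}\prod_{\square\in\lambda}(n+r_\square),
\end{equation}
where $H_\lambda$ is the product of the hook lengths. The $r_\square$ are integers whose maximum, $2\lambda_1-2$, is attained at the corner box. All irreducible representations of $\OO(n)$ are real, so $\int\chi_\lambda(x^2y^2)=d_\lambda^{-1}$. Thus the expectation of $\tr(x^2y^2)^L$ is $\sum_\lambda m_\lambda/d_\lambda$, where $m_\lambda$ is the multiplicity of $\lambda$ in $V^{\otimes L}$. The term $\lambda=(L)$ has a pole at $N=1-2L$, and no other term does. Hence the expansion in $N^{-1}$ diverges for $0<N\le2L-1$.
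\end{proof}

\subsection{An example with a divergent series}

\begin{proof}[Proof of Theorem \ref{thm:range}(2)]
Let $s=-\chi(X)\ge2$, which is even. Integrating out $x_2,\ldots,x_r$ by Schur orthogonality gives
\[
I_\lambda\big(\tr(x_1)^2\big)=d_\lambda^{-s}\int\tr(U)^2\chi_\lambda(U)^2\,dU=(2u_\lambda+1)\,d_\lambda^{-s}
\]
for large $n$, where $u_\lambda$ is the number of removable boxes of $\lambda$. The last step holds because $V\otimes\lambda$ is the sum of the $2u_\lambda+1$ representations obtained by adding or removing a box.

Put $z=N^{-1}$. By Proposition \ref{prop:trunc} and the uniqueness of asymptotic expansions, the series \eqref{eq:O} equals $1+A/B$, where
\[
A=\sum_kA_kz^k=\sum_\lambda2u_\lambda d_\lambda^{-s},\qquad B=\sum_kB_kz^k=\sum_\lambda d_\lambda^{-s}.
\]
Its first two terms are $1+2N^{\chi(X)}$. This agrees with the contributions of the annulus, and of $X$ cut along $x_1$ with the two orderings of its boundary.

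By \eqref{eq:dim}, $d_\lambda^{-s}=H_\lambda^sz^{s|\lambda|}\sum_kh_kz^k$, where $h_k$ is the complete symmetric polynomial of degree $k$ in certain real numbers $y_i$. We have $h_k=\mathbb E[(\sum y_i\xi_i)^k]/k!$ for independent standard exponential variables $\xi_i$. So $h_k\ge0$ for even $k$, a fact due to Hunter \cite{Hu}. For odd $k$, the Cauchy--Schwarz inequality gives $|h_k|\le h_{k-1}+h_{k+1}$. As $s$ is even and $u_\lambda\ge1$ for $\lambda\ne\emptyset$, it follows that
\[
A_k\ge2B_k\ge0\quad(k>0\text{ even}),\qquad|B_k|\le B_{k-1}+B_{k+1}\quad(k\text{ odd}),\qquad B_{sq}\ge(q!)^s,
\]
where the last inequality comes from $\lambda=(q)$.

Suppose that $A/B=\sum_{i\ge2}\eta_iz^i$ converges at some $z\neq0$. Then $|\eta_i|\le C^i$ for some $C\ge1$. For even $k>0$,
\[
2B_k\le A_k\le\sum_{i=2}^kC^i|B_{k-i}|\le3\sum_{\substack{2\le i\le k\\ i\text{ even}}}C^{i+1}B_{k-i}.
\]
By induction, the even coefficients $B_k$ grow at most exponentially. This contradicts $B_{sq}\ge(q!)^s$.
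\end{proof}

\begin{thebibliography}{GRW}
\small
\bibitem[CMR]{CMR} S. Cordes, G. Moore and S. Ramgoolam, Large $N$ 2D Yang--Mills theory and topological string theory, \emph{Comm. Math. Phys.} 185 (1997).
\bibitem[Da]{Da} A. Dahlqvist, Large $N$ limit of Wilson loops on orientable closed surfaces in the light of Koike--Schur--Weyl duality and spin networks, arXiv:2603.11374.
\bibitem[ES]{ES} C. Earle and A. Schatz, Teichm\"uller theory for surfaces with boundary, \emph{J. Differential Geom.} 4 (1970).
\bibitem[EK]{EK} N. El Samra and R. C. King, Dimensions of irreducible representations of the classical Lie groups, \emph{J. Phys. A} 12 (1979).
\bibitem[GRW]{GRW} S. Galatius and O. Randal-Williams, Homological stability for moduli spaces of high dimensional manifolds I, \emph{J. Amer. Math. Soc.} 31 (2018).
\bibitem[Gr]{Gr} A. Gramain, Le type d'homotopie du groupe des diff\'eomorphismes d'une surface compacte, \emph{Ann. Sci. \'Ecole Norm. Sup.} 6 (1973).
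\bibitem[GT]{GT} D. Gross and W. Taylor, Twists and Wilson loops in the string theory of two dimensional QCD, \emph{Nuclear Phys. B} 403 (1993).
\bibitem[GLM]{GLM} R. Guralnick, M. Larsen and C. Manack, Low degree representations of simple Lie groups, \emph{Proc. Amer. Math. Soc.} 140 (2012).
\bibitem[Ha]{Ha} A. Hatcher, On triangulations of surfaces, \emph{Topology Appl.} 40 (1991).
\bibitem[Hu]{Hu} D. B. Hunter, The positive-definiteness of the complete symmetric functions of even order, \emph{Math. Proc. Cambridge Philos. Soc.} 82 (1977).
\bibitem[KT]{KT} K. Koike and I. Terada, Young-diagrammatic methods for the representation theory of the classical groups of type $B_n,C_n,D_n$, \emph{J. Algebra} 107 (1987).
\bibitem[Lem]{Lem} T. Lemoine, Universal dualities for Wilson loops in lattice Yang--Mills, arXiv:2604.16252.
\bibitem[L\'ev]{Le} T. L\'evy, A combinatorial formula for Wilson loop expectations on compact surfaces, arXiv:2603.08509.
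\bibitem[L\"u]{Lu} W. L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.
\bibitem[M1]{M1} M. Magee, Random unitary representations of surface groups I: asymptotic expansions, \emph{Comm. Math. Phys.} 391 (2022).
\bibitem[M2]{M2} M. Magee, Random unitary representations of surface groups II: the large $n$ limit, \emph{Geom. Topol.} 29 (2025), 1237--1281.
\bibitem[MP1]{MP1} M. Magee and D. Puder, Matrix group integrals, surfaces, and mapping class groups I: $\UU(n)$, \emph{Invent. Math.} 218 (2019).
\bibitem[MP2]{MP2} M. Magee and D. Puder, Matrix group integrals, surfaces, and mapping class groups II: $\OO(n)$ and $\Sp(n)$, \emph{Math. Ann.} 388 (2024), 1437--1494; arXiv:1904.13106.
\bibitem[Mat]{Mat} S. Matsumoto, Jucys--Murphy elements, orthogonal matrix integrals, and Jack measures, \emph{Ramanujan J.} 26 (2011).
\bibitem[NRS]{NRS} S. Naculich, H. Riggs and H. Schnitzer, Two-dimensional Yang--Mills theories are string theories, arXiv:hep-th/9305097.
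\bibitem[Qu]{Qu} D. Quillen, Higher algebraic $K$-theory I, \emph{Lecture Notes in Math.} 341, Springer, 1973.
\bibitem[Se]{Se} A. Sengupta, The volume measure for flat connections as limit of the Yang--Mills measure, \emph{J. Geom. Phys.} 47 (2003).
\bibitem[St]{St} M. Stukow, Dehn twists on nonorientable surfaces, \emph{Fund. Math.} 189 (2006).
\bibitem[We]{We} M. Weiss, What does the classifying space of a category classify?, \emph{Homology Homotopy Appl.} 7 (2005).
\bibitem[ZJ]{ZJ} P. Zinn-Justin, Jucys--Murphy elements and Weingarten matrices, \emph{Lett. Math. Phys.} 91 (2010).
\end{thebibliography}

\end{document}
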